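\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\bar\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\ft}{\mathfrak t}

\title{The critical window of the interchange process\\ on the Hamming graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the critical window of the interchange process on the Hamming graph $H(d,n)$ for every fixed $d$. With $N=n^d$, there is a time $t_c$ such that the following holds at time $t_c+\lambda N^{2/3}/2$. If $\lambda\to-\infty$, all cycles have length $o(N^{2/3})$. If $\lambda$ converges, the cycle lengths divided by $N^{2/3}$ converge to an explicit functional of Brownian motion with parabolic drift. If $\lambda\to\infty$, however slowly, and $\lambda\le N^{1/3}/\mathrm{polylog}(N)$, the long cycles have total length $(2+o(1))\lambda N^{2/3}$ and Poisson--Dirichlet proportions. For $d=2$ one can take $t_c=n^2/2$. The same picture holds on every regular graph whose degree exceeds a fixed power of $\gamma^{-1}\log N$, where $\gamma$ is the absolute spectral gap.
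\end{abstract}

\section{Introduction and main results}

Let $G=(V,E)$ be a graph with $N$ vertices, each carrying a particle. At the times of a Poisson process of rate one, pick a uniform edge and exchange the particles at its ends. The permutation $\sigma_t$ produced by time $t$ is the interchange process. We write $L_1\ge L_2\ge\cdots$ for the lengths of its cycles, followed by zeros.

Interest in these cycles goes back to T\'oth's representation of the quantum Heisenberg ferromagnet~\cite{Toth}. Long cycles are known to appear on trees~\cite{Angel,Hammond}, on the complete graph~\cite{Schramm,Ber} and on the hypercube~\cite{KMU,HS}. They appear at large times on $\mathbb Z^d$, by work of Elboim and Sly~\cite{ES} for $d\ge5$ and of Klippel~\cite{Klippel} for $d\ge3$. Their proportions follow the Poisson--Dirichlet law on the complete graph~\cite{Schramm} and, at large times, on tori~\cite{Klippel}.

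The Hamming graph $H(d,n)$ has vertex set $\{0,\dots,n-1\}^d$, and two vertices are adjacent if they differ in one coordinate. Mi\l o\'s and \c Seng\"ul~\cite{MS} located the transition on $H(2,n)$: at time $cn^2$ the cycles have logarithmic length if $c<1/2$, and reach length $n^{2-o(1)}$ if $c>1/2$. Adamczak, Kotowski and Mi\l o\'s~\cite{AKM} improved the latter to order $n^2$.

Both Schramm~\cite{Schramm} and the authors of~\cite{AKM} ask what happens near the transition itself. On the complete graph, Berestycki and Kozma~\cite{BK} computed the expected number of cycles of each length, and Goldschmidt and Yeo~\cite{GY} announced that the Poisson--Dirichlet law emerges within a window of width $N^{2/3}$. We know of no result on the critical window for any other graph. For percolation there is a developed theory~\cite{BCHSS,FHHH,BBN}, but it relies on monotonicity and on the BK inequality. These tools are not available for cycles, because one more swap can cut a cycle in two.

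In this paper we answer the question for $H(d,n)$ and for a large class of other graphs. To describe the limit, let $\mathbf B$ be a Brownian motion and let $R$ be the process $\mathbf B(r)+\lambda r-r^2/2$ reflected at its running minimum. Place Poisson points of unit intensity under the graph of $R$. Read the picture from left to right while keeping a stack of intervals which tile $[0,b]$. Initially the stack is empty and $b=0$.
\begin{itemize}
\item At a Poisson point of height $y>b$, put $[b,y]$ on top of the stack.
\item At a Poisson point of height $y<b$, remove the interval containing $y$ and close the gap.
\item When $R$ comes down to $b>0$, remove the top interval and record a cut.
\end{itemize}
The cuts divide each excursion interval of $R$ into finitely many pieces. Let $\xi^\lambda$ be the decreasing sequence of the lengths of all these pieces. Let $\mathrm{PD}(1)$ be the law of the ordered lengths in uniform stick-breaking. Convergence of sequences refers to finite-dimensional distributions.

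\begin{theorem}\label{thm:hamming}
There is an absolute constant $B$ with the following property. Fix $d\ge1$, and let $G=H(d,n)$ and $N=n^d$. There are times $t_c=N/2+O(N(\log N)^B/n)$ such that the following holds as $n\to\infty$, at any time
\[
t=t_c+\tfrac12\lambda N^{2/3}\ge0,\qquad \lambda=\lambda(n).
\]
\begin{enumerate}
\item[(i)] If $\lambda\to-\infty$, then $L_1/N^{2/3}\to0$ in probability.
\item[(ii)] If $\lambda\to\lambda_0\in\mathbb R$, then $(L_i/N^{2/3})_{i\ge1}$ converges in distribution to $\xi^{\lambda_0}$.
\item[(iii)] If $\lambda\to\infty$ and $\lambda\le N^{1/3}(\log N)^{-B}$, then $(L_i/(2\lambda N^{2/3}))_{i\ge1}$ converges in distribution to $\mathrm{PD}(1)$.
\end{enumerate}
For $d\le2$ one can take $t_c=N/2$.
\end{theorem}

The proof uses neither the product structure nor any symmetry. For a connected $D$-regular graph with transition matrix $P$, let $1-\gamma$ be the largest absolute value of a nontrivial eigenvalue of $P$, and put $\Lambda=\gamma^{-1}\log N$.

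\begin{theorem}\label{thm:main}
There is an absolute constant $B$ such that the following holds for every sequence of $D$-regular graphs with $N\to\infty$ and $D\ge\Lambda^B$. There are times $t_c$ with $|t_c-N/2|\le\Lambda^BN/D$ for which (i)--(iii) hold, with $\Lambda$ in place of $\log N$ in (iii).
\end{theorem}

On $H(d,n)$ we have $D=d(n-1)$ and $\gamma\ge1/(2d)$ for $n\ge3$. So Theorem~\ref{thm:hamming} follows after doubling $B$, and Theorem~\ref{thm:main} also allows $d$ to grow like a small power of $n$. For $d\le 2$ the uncertainty in $t_c$ is $o(N^{2/3})$, which does not affect (i)--(iii).

For $d\ge4$ the window does not contain $N/2$. Indeed, each cycle lies in a cluster of the edges used so far, and up to time $N/2+N/(4D)$ these clusters have mean size $O(D)=o(N^{1/3})$. Thus $t_c\ge N/2+N/(4D)$. In large dimension the window is narrower than any fixed power of $1/n$, and we have to analyse it without knowing where it is.

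\subsection{Heuristics and the outline of the paper}

We add a second kind of swap, between uniformly chosen pairs of vertices, and prove that near the critical point the two kinds are interchangeable. A swap matters for the long cycles only if both of its endpoints lie on long cycles. Such an endpoint sits in a small tree, tied to the rest of its cycle by a single long chain of swaps. Erasing the beginning of the chain leaves the large-scale picture unchanged. It also moves the endpoint along a random walk path, and hence to a uniform vertex. So the effect of a swap hardly depends on where its endpoints are.

The error in this comparison is small, but over a time of order $N$ it can add up to much more than the width of the window. We therefore use the comparison to derive differential equations for the moments of the cycle lengths, and define $t_c$ by the size of the second moment. This leaves a time interval only slightly longer than the window, on which we can replace all swaps by uniform ones. In the supercritical phase the replacement is repeated on every dyadic scale of cycle lengths.

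The plan of checking Aldous's moment conditions~\cite{Aldous} just below the window comes from work on percolation~\cite{BBSW,BBN}. Our pins are the ghost field of~\cite{AB}, and Lemma~\ref{lem:mass} uses a continuous version of Schramm's doubling argument~\cite{Schramm}. A chain of swaps is also used to simulate a distant transposition in~\cite{Klippel}.

\subsection*{Outline of the paper}
Section~\ref{sec:def} sets up the notation. Section~\ref{sec:comp} proves the comparison and a concentration bound. In Section~\ref{sec:below} we follow the process up to the window and define $t_c$. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, and Section~\ref{sec:open} lists what remains open.

\section{Definitions and preliminary results}\label{sec:def}

The letter $C$ denotes absolute constants. We write $X\lesssim Y$ if $X\le\Lambda^CY$, and $O^*(Y)$ for a quantity of absolute value $\lesssim Y$. We fix an absolute constant $A$ much larger than all these exponents, which do not depend on it, and put
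\[
K=\Lambda^A,\qquad B=100A,\qquad \ell=\lceil20\Lambda\rceil .
\]
Thus $N\ge D\ge K^{100}$, and $O^*(K^{-1/20})=o(1)$. A quantity is \emph{negligible} if it is $O(N^{-k})$ for every $k$. An event holds \emph{with overwhelming probability} if its complement has negligible probability, and \emph{with high probability} if its complement has probability $o(1)$.

\subsection{Poissonian construction and loops}

A \emph{point} is an element $(v,t)$ of $V\times\mathbb R/\mathbb Z$, and $t$ is its \emph{height}. The points above $v$ form the \emph{bar} of $v$. A \emph{bridge} joins two points of the same height on different bars.

Under $\P_{\beta,s}$ the set $\omega$ of bridges is the union of two independent Poisson processes. \emph{Short} bridges have intensity $\beta/D$ on each edge of $G$, and \emph{long} bridges have intensity $s/(N-1)$ on each pair of vertices. We also view $\omega$ as a multigraph on $V$. Let $J(v,w)$ be the total intensity. We always assume $0<\beta+s\le1+1/\ell$, so that $J\le2/D$. Since $P$ has trace zero, $1-\gamma\ge1/(N-1)$. Hence the nontrivial eigenvalues of the symmetric stochastic matrix $J/(\beta+s)$ are at most $1-\gamma$ in absolute value, and
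\begin{equation}\label{eq:mix}
\big|(\beta+s)^{-k}J^k(v,w)-1/N\big|\le N^{-20}\qquad(k\ge\ell).
\end{equation}

The cyclic random walk~\cite{Toth,Angel} moves up the bars at unit speed and crosses every bridge it meets. Its closed trajectories are called \emph{loops}. An \emph{arc} from a point $p$ is a segment of a loop which starts just above $p$. A loop $\cC$ has integer length $|\cC|$, and contains exactly $|\cC|$ points of each height. Under $\P_{\beta,0}$ the loop lengths are distributed as the cycle lengths of $\sigma_{\beta N/2}$, and we denote them by $L_i$ as well. Put
\[
S_j=\frac1N\sum_{\cC}|\cC|^j,\qquad M_h=\frac1N\sum_{\cC}|\cC|(1-e^{-h|\cC|}),\qquad \chi(\beta)=\E_{\beta,0}S_2 .
\]
Since $S_{j+1}$ is the $j$th moment of the loop length of a uniform point,
\begin{equation}\label{eq:mono}
1=S_1\le S_2\le\cdots,\qquad S_{a+1}S_{b+1}\le S_{a+b+1},\qquad M_h\ge h/2\quad(h\le1).
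\end{equation}
Adding a bridge merges two loops of some lengths $a,b$, or splits one loop into two such loops. This changes $M_h$ by $\pm\delta M$, where
\begin{equation}\label{eq:jump}
\delta M=\frac{ae^{-ha}(1-e^{-hb})+be^{-hb}(1-e^{-ha})}N\le\frac2{hN}(1-e^{-ha})(1-e^{-hb}).
\end{equation}
As $s$ increases, two loops merge at rate $|\cC||\cC'|/(N-1)$. For each $0<a<|\cC|$, a loop splits into lengths $a$ and $|\cC|-a$ at rate $|\cC|/(2(N-1))$.

\subsection{Marks and tasks}

We observe the loops through a random set of points called \emph{marks}, independent of $\omega$. There are two settings.
\begin{enumerate}
\item[(P)] The marks are \emph{pins}, which form a Poisson process of intensity $h\in[K^2/N,1]$ per unit length. We put $\zeta=\Lambda^2/(hN)$.
\item[(L)] There are $j\in\{2,3,4\}$ labelled independent uniform marks, and no pins. We assume that $L_1\le\zeta N$ with overwhelming probability, for some $\zeta\le1/K$.
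\end{enumerate}
In both settings $\zeta\le1/K$, and with overwhelming probability
\begin{equation}\label{eq:short}
\text{every arc without pins has at most $2\zeta N$ points of any given height.}
\end{equation}
Let $\tau$ be the permutation sending each mark to the next mark on its loop. Let $a(p)$ be the first mark after the point $p$, if there is one. Adding a bridge between $p$ and $p'$ replaces $\tau$ by $(a(p)\;a(p'))\tau$. Here the transposition is read as the identity if the two marks coincide or one is undefined.

In (P), a \emph{task} is to contain a pin, and its \emph{value} is $M_h$. In (L), a task is to contain a given set of $b\ge1$ marks, and its value is $N^{-b}S_{b+1}$. A \emph{list} $\ft$ consists of at most four tasks, with disjoint sets in (L). Its value $v(\ft)$ is the product of their values. Points $p_1,\dots,p_k$ \emph{perform} $\ft$ if there are disjoint arcs from these points which do the respective tasks. If the $p_i$ are independent and uniform, then
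\begin{equation}\label{eq:value}
\P(p_1,\dots,p_k\text{ perform }\ft\mid\omega)\le v(\ft).
\end{equation}
To see this, extend each arc up to the next $p_i$ on its loop. The marks on the extended arcs do the tasks independently, and no arc is longer than its loop. Finally, a \emph{link} is an arc without pins between points on two different bars.

\subsection{Balls and scaffolds}

Fix a set of at most six vertices, called \emph{seeds}. The \emph{interior} is the set of vertices at distance less than $\ell$ from the seeds in the multigraph of bridges. The \emph{ball} is the set of bridges with an end in the interior. An end of such a bridge outside the interior is an \emph{exit}. The \emph{outer arc} of an exit is the arc which starts there and stops when it next arrives at an exit. Outer arcs are disjoint and cross no bridge of the ball. The ball is \emph{clean} if it is a forest in which no two seeds are connected. In a clean ball, different exits lie on different bars.

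Let $U$ be a set of at most $3\ell$ vertices. A \emph{scaffold} on $U$ is a sequence of distinct bridges forming at most $20$ walks of length at most $\ell$, each starting in $U$ or on an earlier walk. It is \emph{closed} if its last walk is a single bridge whose two ends are in $U$ or on earlier walks. Give sequences of bridges the measure $\nu$, the product of their intensities. Scaffolds have total measure $\lesssim1$, and closed scaffolds have total measure $\lesssim1/D$. The Mecke formula~\cite[Theorem~4.4]{LP} says that, summing over sequences $\Sigma$ of distinct bridges of $\omega$,
\begin{equation}\label{eq:mecke}
\E\sum_{\Sigma}f(\Sigma,\omega\setminus\Sigma)=\int\E f(\Sigma,\omega)\,\nu(d\Sigma).
\end{equation}

\begin{lemma}\label{lem:scaffold}
Let $F$ be empty, or the union of two vertex-disjoint paths of $\ell$ bridges starting at two seeds. Form the ball in $\omega\cup F$, and let $U$ consist of the seeds and the vertices of $F$. Choose at most six exits and interior vertices. Then there is a scaffold $\Sigma\subset\omega$ on $U$, contained in the ball, such that the chosen exits are ends of bridges of $\Sigma\cup F$ and the chosen vertices are on $\Sigma$ or in $U$. If the ball is not clean, $\Sigma$ can be taken closed. All outer arcs are arcs of $\omega\setminus\Sigma$.
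\end{lemma}
\begin{proof}
For each vertex of the ball outside $U$, choose a parent bridge leading closer to the seeds. It belongs to $\omega$, and following parent bridges leads to $U$ in at most $\ell$ steps. Take these paths from the chosen vertices and from the interior ends of the bridges at the chosen exits. Add those bridges, unless they are already included or belong to $F$.

The parent bridges and $F$ form a forest in which no two seeds are connected. So a ball which is not clean contains another bridge. Include the paths to its two ends and list that bridge last. The final claim holds because $\Sigma\cup F$ lies in the ball.
\end{proof}

Lemma~\ref{lem:scaffold} and~\eqref{eq:mecke} give the following, which we call the \emph{scaffold bound}. The probability that some outer arcs perform a list, possibly together with a disjoint link, is $\lesssim$ the supremum of the probability that arcs from deterministic points do so. We gain a factor $1/D$ if the ball is not clean. For each further mark required to be on an interior bar, we gain a factor $h$ in (P), by the Mecke formula for pins, and a factor $1/N$ in (L).

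\section{Comparison with the complete graph}\label{sec:comp}

\subsection*{Heuristics of the section}
An arc is not affected by removing bridges that it does not cross. This is the only monotonicity we have. It allows us to remove the path which leads an arc out of a ball, and by~\eqref{eq:mix} the far end of that path is uniform. Several arcs can be treated at once provided that they leave by separate paths. If they do not, then the ball has a cycle or some arc returns to the ball from outside, and both events are unlikely.

\bigskip
The first lemma takes the place of the BK inequality.

\begin{lemma}\label{lem:arms}
Let $W=W(\omega)\in[0,1]$ grow by a factor at most $e^{1/\ell}$ when a bridge is added. For every list $\ft$ and all points $p_i,y,y'$, up to negligible terms,
\begin{align}
\E[W;\ p_1,\dots,p_k\text{ perform }\ft]&\lesssim\E[Wv(\ft)],\label{eq:armA}\\
\E[W;\ \text{they do so disjointly from a link from $y$ to $y'$}]&\lesssim(1/D+\zeta)\,\E[Wv(\ft)].\label{eq:armB}
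\end{align}
\end{lemma}
\begin{proof}
Let $Q(\ft)$ and $Q'(\ft)$ be the suprema of the two left sides over all choices of points. We induct on the number of marks that $\ft$ requires and, for a given number, downwards on the number of tasks. Suppose the event occurs. Stop each arc as soon as its task is done, and call the marks which do the tasks \emph{required}. Take the vertices of the given points as seeds, with $F=\emptyset$. Adding a scaffold increases $W$ by at most a bounded factor, so the scaffold bound applies with the weight $W$.

If there is a link and the ball is clean, then $y$ and $y'$ are in different trees. So the link contains an outer arc from an exit $z$ of another tree to an exit $z'$ of the tree of $y'$. This outer arc is again a link.

\emph{Case 1: a required mark is on an interior bar, or the required marks of one arc lie on several outer arcs.} Suppose that $i$ required marks are on interior bars. Grouping the others by their outer arcs gives a list $\ft'$, performed by exits, which comes earlier in the induction. The contribution to $Q(\ft)$ is $\lesssim h^iQ(\ft')$ in (P) and $\lesssim N^{-i}Q(\ft')$ in (L). By induction and~\eqref{eq:mono}, this is $\lesssim\E[Wv(\ft)]$. For $Q'(\ft)$ we gain $1/D$ if the ball is not clean. If it is clean, we keep the link from $z$ to $z'$ and use $Q'(\ft')$.

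Outside Case 1, the $i$th task is done by a single outer arc, which starts at an exit $x_i$.

\emph{Case 2: the ball is not clean.} The contribution to $Q(\ft)$ or $Q'(\ft)$ is $\lesssim Q(\ft)/D$.

\emph{Case 3: the ball is clean.} Divide it into \emph{branches}, each consisting of a root bridge at a seed and the subtree beyond it. As scaffold we use the tree paths to the exits under consideration. Call one of these exits \emph{private} if its branch contains none of the others. Its path is then a walk of $\ell$ bridges from a seed on which no other walk needs to start. By~\eqref{eq:mix}, under $\nu$ we may replace a private exit by an independent uniform point, at the cost of a bounded factor.

Let $\Gamma$ be the set of branches containing $x_1,\dots,x_k$, and $z'$ if there is a link. Suppose first that $|\Gamma|$ is smaller than the number of arcs, the link included. Every arc starts on the bar of a seed and later crosses a bridge of $\Gamma$. Its first such crossing is either outwards along a root bridge or inwards at an exit. Each root bridge is crossed outwards by at most one arc. So some arc reaches an exit $z_0'$ in $\Gamma$ by an outer arc from an exit $z_0$ outside $\Gamma$. This outer arc has no pin. Among $x_1,\dots,x_k,z_0,z_0'$ the exit $z_0$ is private. Averaging over it and using~\eqref{eq:short} gives a contribution $\lesssim\zeta Q(\ft)$.

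Otherwise the exits defining $\Gamma$ lie in different branches. If there is no link, they are all private, and~\eqref{eq:value} gives a contribution $\lesssim\E[Wv(\ft)]$. If there is a link, then $z'$ is private among $x_1,\dots,x_k,z,z'$, since $z$ is in another tree. Averaging over $z'$ gives $\lesssim\zeta Q(\ft)$ again.

Altogether $Q(\ft)\lesssim\E[Wv(\ft)]+(1/D+\zeta)Q(\ft)$, up to a negligible term. As $1/D+\zeta\le2/K$, the last term can be absorbed into the left side. This proves~\eqref{eq:armA}, and the bounds for $Q'(\ft)$ then give~\eqref{eq:armB}.
\end{proof}

The next result is the main step of the paper.

\begin{proposition}\label{prop:comp}
In setting (P), let $\Phi$ be an integrable function of the cycle type of $\tau$ which changes by at most $1$ under a transposition. Then
\[
|\partial_\beta\E\Phi-\partial_s\E\Phi|\lesssim N\,\E\big[(1/D+\zeta)M_h^2+M_h^3+hM_h\big].
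\]
In setting (L), with sums over positive integers,
\[
|\partial_\beta\E S_j-\partial_s\E S_j|\lesssim\E\Big[(1/D+\zeta)\sum_{a+b=j}S_{a+1}S_{b+1}+\sum_{a+b+c=j}S_{a+1}S_{b+1}S_{c+1}+S_j\Big].
\]
\end{proposition}
\begin{proof}
In (L) let $\Phi$ be the indicator that $\tau$ is a single cycle, so that $\E\Phi=N^{1-j}\E S_j$. In both settings put
\[
\Psi_\omega(p,p')=\Phi\big((a(p)\;a(p'))\tau\big)-\Phi(\tau).
\]
If this is nonzero, then $p,p'$ perform a list of two tasks, which in (L) involves all the marks. Let $\mathcal R$ be the right side of the claimed bound, divided by $N$ in (P) and by $N^j$ in (L). Let $\bar\Psi$ be the mean of $\Psi$ at two independent uniform points. We will show that for all $p,p'$ on different bars,
\begin{equation}\label{eq:point}
\big|\E\Psi_\omega(p,p')-(\beta+s)^{2\ell}\bar\Psi\big|\lesssim\mathcal R .
\end{equation}
Each of $\partial_\beta\E\Phi$ and $\partial_s\E\Phi$ is $N/2$ times an average of $\E\Psi_\omega(p,p')$ over such pairs, so~\eqref{eq:point} proves the proposition.

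Take the vertices of $p$ and $p'$ as seeds. Let $F$ range over the pairs of vertex-disjoint paths of $\ell$ bridges from the two seeds. Let $x_F,x_F'$ be the points where the two paths end.

\emph{Step 1: good balls.} Call the ball \emph{good} if it is clean, no interior bar has a mark, at most two outer arcs have marks, and every outer arc without marks ends at the exit where it started. We claim that for a good ball
\begin{equation}\label{eq:slide}
\Psi_\omega(p,p')=\sum_{F\subset\omega}\Psi_{\omega\setminus F}(x_F,x_F').
\end{equation}
The paths in $F$ are tree paths to two exits, and in $\omega\setminus F$ these exits are cut off from the ball. An outer arc without marks then closes into a loop, and the term vanishes. So only a pair $F$ leading to two marked outer arcs can contribute.

A tree of bridges produces a single loop, and the outer arcs without marks act as leaves of the trees. If one of the two trees has no marked outer arc, its seed is therefore on a loop without marks, and both sides of~\eqref{eq:slide} vanish. Otherwise each tree has exactly one, which determines $F$. A loop of $\omega$ arriving at $x_F$ then tours the first tree, passes through $p$, meets no mark, and leaves again at $x_F$. The same holds for $x_F'$ and $p'$. Hence $\omega$ and $\omega\setminus F$ induce the same $\tau$, and the first marks after $p,p'$ in $\omega$ are the first marks after $x_F,x_F'$ in $\omega\setminus F$. This proves~\eqref{eq:slide}.

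\emph{Step 2: other balls.} A \emph{source} is a mark on an interior bar or an outer arc with a mark. Call the ball \emph{relevant} if it has at least two sources and, in (L), every mark belongs to a source. For $F$ empty or any fixed pair of paths,
\begin{equation}\label{eq:bad}
\P(\text{the ball of $\omega\cup F$ is relevant and not good})\lesssim\mathcal R .
\end{equation}
This follows from the scaffold bound and Lemma~\ref{lem:arms} with $W=1$. If an interior bar has a mark, we get $h\E M_h$ in (P) and $N^{-j}\E S_j$ in (L), using~\eqref{eq:mono}. If not, and there are at least three sources, we get the expected value of a list of three tasks. In the remaining case two outer arcs perform a list of two tasks. Then either the ball is not clean or a third outer arc is a link, and we gain the factor $1/D+\zeta$.

If $\Psi_\omega(p,p')\ne0$, the ball of $\omega$ is relevant. If $\Psi_\omega(x_F,x_F')\ne0$, the ball of $\omega\cup F$ is relevant. In both cases the reason is that the loops concerned consist of outer arcs and pieces of interior bars. By~\eqref{eq:bad} and~\eqref{eq:mecke}, balls which are not good thus contribute $O^*(\mathcal R)$ to the expectation of either side of~\eqref{eq:slide}. Applying~\eqref{eq:mecke} once more,
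\[
\E\Psi_\omega(p,p')=\int\E\Psi_\omega(x_F,x_F')\,\nu(dF)+O^*(\mathcal R).
\]

\emph{Step 3: mixing.} By~\eqref{eq:armA}, $|\E\Psi|\lesssim D\mathcal R$ at any two points. Pairs of walks of length $\ell$ which repeat a vertex have $\nu$-measure $\lesssim1/D$, so we may extend the integral to all pairs of walks. These have total measure $(\beta+s)^{2\ell}$, and by~\eqref{eq:mix} their endpoints are independent and uniform up to a relative error $O(N^{-19})$. This gives~\eqref{eq:point}.
\end{proof}

For concentration we use the two-function inequality of O'Donnell, Saks, Schramm and Servedio~\cite[Section~3]{OSSS}. Let $\omega=(\omega_e)$ have finitely many independent coordinates, and let $\omega^e$ be $\omega$ with coordinate $e$ resampled. If $f\in[0,1]$ is computed by an adaptive algorithm which queries $e$ with probability $\delta_e$, then for bounded $g$,
\begin{equation}\label{eq:osss}
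|\mathrm{Cov}(f,g)|\le\sum_e\delta_e\,\E|g(\omega)-g(\omega^e)|.
\end{equation}
It is stated there for coordinates with finitely many values. The proof, which resamples the queried coordinates one at a time, does not use this.

\begin{lemma}\label{lem:conc}
There is an absolute constant $C_1$ such that the following holds. Let $h\in[K^2/N,1]$ and $\mu\ge\max(\E M_h,N^{-1/3})$. If
\[
\delta:=\Lambda^{C_1}\frac{\mu^{3/2}}{h\sqrt N}\le\mu,
\]
then $|M_h-\E M_h|\le\delta$ with overwhelming probability.
\end{lemma}
\begin{proof}
Let $Y=\pm(M_h-\E M_h)$ and $\delta_0=\delta/\Lambda^2$, and put
\[
g=e^{-(\delta-Y)_+/\delta_0},\qquad W=e^{-|\delta-Y|/\delta_0}.
\]
Since $\mu^3N\ge1$, \eqref{eq:jump} shows that one bridge changes $Y$ by at most $\delta_0/\ell$. So $W$ is allowed in Lemma~\ref{lem:arms}. The last two factors in~\eqref{eq:jump} form the conditional probability that the ends of the new bridge perform two tasks in (P). Hence, for any bridge $b$ and up to negligible terms,
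\[
\E|g(\omega\cup\{b\})-g(\omega)|\lesssim\frac{\E[WM_h^2]}{\delta_0hN}\lesssim\frac{\mu^2\,\E g}{\delta_0hN}.
\]
In the last step we used that $W\le g$, and that $W\le e^{-\Lambda^2}$ when $M_h>3\mu$.

Let $\omega_e$ be the set of bridges on the pair $e$. Insert these in order of height and use~\eqref{eq:mecke}. Deleting the bridges of $e$ above a given height changes the law of $\omega$ by a density at most $e^{J(e)}\le2$. So $\E|g(\omega)-g(\omega^e)|$ is at most $4J(e)$ times the supremum over $b$ of the left side above.

Now $M_h$ is the average, over a uniform point $p$ and an exponential time $T$ of rate $h$, of the indicator $f$ that the loop of $p$ is longer than $T$. To compute $f$, follow the loop until it closes or time $T$ has passed, and query all pairs containing a visited vertex. The walk lasts for a mean time $\E M_h/h$, and jumps to unvisited vertices at rate at most $2$. So on average $\sum_e\delta_eJ(e)\le C\mu/h$. Averaging~\eqref{eq:osss}, we obtain up to a negligible term
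\[
\E[Yg]\le\Lambda^C\frac{\mu^3}{h^2N\delta_0}\E g\le\delta_0\E g,
\]
provided $C_1$ is large enough. Finally $(Y-\delta_0)g$ is always at least $-\delta_0e^{-\Lambda^2}$, and it is at least $\delta-\delta_0$ when $Y\ge\delta$. So $\P(Y\ge\delta)$ is negligible.
\end{proof}

\section{Cycle lengths below the critical window}\label{sec:below}

Until Proposition~\ref{prop:transfer} we take $s=0$. For $\beta<1$ the loops are close to the clusters of $\omega$. Put $\beta_0=1-1/K$.

\begin{lemma}\label{lem:start}
For $\beta=1-u<1$,
\[
u^{-1}-O^*\big(u^{-2}/D+u^{-4}/N\big)\le\chi(\beta)\le u^{-1}.
\]
At $\beta_0$ we have $\chi=(1+o(1))K$, $\E S_3=(1+o(1))K^3$ and $\E S_4=O(K^5)$.
\end{lemma}
\begin{proof}
The cluster of a vertex is dominated by a Poisson$(\beta)$ branching process. Its total progeny $\mathcal T$ satisfies $\E\mathcal T=u^{-1}$, $\E\mathcal T^2=u^{-3}$ and $\E\mathcal T^k=O(u^{1-2k})$ for fixed $k$. Given the tree, two individuals land on the same vertex with probability at most $\mathcal T^2/D$. If none do, the cluster is a single loop of length $\mathcal T$. This gives everything except the lower bound on $\chi$.

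Suppose no vertex of a self-avoiding path in $\omega$ lies on a cycle of the multigraph. Then all bars of the path belong to one loop, and no other self-avoiding path has the same ends. So $\chi$ is at least the expected number of such paths from a uniform vertex. All walks from a vertex have $\nu$-measure $u^{-1}$. We subtract the walks which repeat a vertex, and the paths for which another walk, using different bridges, starts and ends on the path. In either case a segment of the walk is part of a closed walk of some length $k\ge2$. By~\eqref{eq:mix} the subtracted measure is at most
\[
Cu^{-2}\sum_{k\ge2}k\beta^k\max_vP^k(v,v)\lesssim u^{-2}\big(1/D+u^{-2}/N\big).\qedhere
\]
\end{proof}

We now continue past the range of this approximation.

\begin{proposition}\label{prop:ode}
There is a first $\beta_*\in(\beta_0,1+2/K)$ with $\chi(\beta_*)=N^{1/3}/K$. Put $\beta_c=\beta_*+KN^{-1/3}$. Uniformly for $\beta\in[\beta_0,\beta_*]$, with $u=1/\chi(\beta)$,
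\begin{equation}\label{eq:ode}
u=\beta_c-\beta+O^*\big(u/D+u^2+N^{-1/3}/K\big),\qquad \E S_3=(1+o(1))\chi^3,\qquad \E S_4\lesssim\chi^5 .
\end{equation}
Moreover $\beta_c=1+O^*(1/D)+o(N^{-1/3})$.
\end{proposition}
\begin{proof}
Consider the maximal interval starting at $\beta_0$ on which
\begin{equation}\label{eq:boot}
\beta\le1+2/K,\qquad K/2\le\chi\le N^{1/3}/K,\qquad \chi^3/2\le\E S_3\le2\chi^3 .
\end{equation}
For $\beta$ in this interval let $h=1/(\chi N^{1/3})$. Since $M_{2h}\le2hS_2$, Lemma~\ref{lem:conc} applies to $h$ and $2h$ with $\mu=2N^{-1/3}$, and gives $\delta\lesssim\chi N^{-2/3}$. The variable
\[
2M_h-M_{2h}=\frac1N\sum_\cC|\cC|(1-e^{-h|\cC|})^2
\]
has mean at most $h^2\E S_3\le2\chi N^{-2/3}$. So it is $\lesssim\chi N^{-2/3}$ with overwhelming probability. This forces $hL_1\lesssim1$, and then $h^2S_3\lesssim2M_h-M_{2h}$. Also $0\le S_2-M_h/h\le hS_3/2$. Thus with overwhelming probability
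\begin{equation}\label{eq:wop}
L_1\lesssim\chi N^{1/3},\qquad S_3\lesssim\chi^3,\qquad |S_2-\chi|\lesssim\chi^2N^{-1/3}.
\end{equation}
In particular setting (L) is available with $\zeta\lesssim\chi N^{-2/3}$.

The rates of merging and splitting by long bridges give
\[
\partial_s\E S_j=\frac N{2(N-1)}\sum_{a=1}^{j-1}\binom ja\E[S_{a+1}S_{j-a+1}]-O(\E S_{j+2}/N),
\]
where the subtracted term is nonnegative. We combine this with Proposition~\ref{prop:comp} and~\eqref{eq:wop}, using $\E S_2^2=\chi^2+\mathrm{Var}\,S_2$ and $S_{j+2}\le L_1^{j-1}S_3$. With $\eta=1/D+u+N^{-1/3}/u$, the derivatives in $\beta$ satisfy
\begin{align*}
u'&=-1+O^*\big(1/D+u+N^{-2/3}/u^2\big),\\
(\E S_3)'&=(3+O^*(\eta))\,\chi\,\E S_3,\\
(\E S_4)'&\le(4+O^*(\eta))\,\chi\,\E S_4+O^*(\chi^6).
\end{align*}
The first equation gives $u'=-1+o(1)$ and $\chi'=(1+O^*(\eta))\chi^2$. Hence $\int\chi\eta\,d\beta\le2\int\eta\,du/u\lesssim1/K$. So $\E S_3/\chi^3$ changes by a factor $1+o(1)$, and $\E S_4/\chi^4\lesssim\chi$. By Lemma~\ref{lem:start} and continuity, the interval~\eqref{eq:boot} can only end when $\chi=N^{1/3}/K$. Integrating the first equation from $\beta$ to $\beta_*$ completes the proof of~\eqref{eq:ode}.

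For the last claim take $\beta=1-\max(D^{-1/2},N^{-1/4})$. By Lemma~\ref{lem:start}, this lies in $[\beta_0,\beta_*]$ and $u=1-\beta+O^*(1/D+N^{-1/2})$. Compare with~\eqref{eq:ode}.
\end{proof}

Our aim is to study $\beta=\beta_c+\eps$ for a given sequence $\eps\le K^{-30}$. Put
\[
\be=\max(\eps,N^{-1/3}),\qquad u=K\be,
\]
and let $\beta_b\in[\beta_0,\beta_*]$ satisfy $\chi(\beta_b)=1/u$. By~\eqref{eq:ode}, $\beta_c-\beta_b=u+o(\be)$. We call the configuration of short bridges at $\beta_b$ the \emph{base}.

\begin{lemma}\label{lem:base}
With high probability the base satisfies
\begin{equation}\label{eq:base}
1/S_2=\beta_c-\beta_b+o(\be),\qquad S_3=(1+o(1))S_2^3,\qquad S_4\le K^{1/2}S_2^5 .
\end{equation}
These bounds imply $L_1=o(S_2N^{1/3})$.
\end{lemma}
\begin{proof}
Let $w=uN^{1/3}\ge K$ and $h=u^2w^{-3/4}$. Lemma~\ref{lem:conc} with $\mu=2h\chi$ shows that $M_h$ and $M_{2h}$ are within $O^*(h\chi w^{-9/8})$ of their means. By Taylor's formula,
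\[
S_2=\frac{4M_h-M_{2h}}{2h}+O(h^2S_4),\qquad S_3=\frac{2M_h-M_{2h}}{h^2}+O(hS_4).
\]
As $\E S_4\lesssim\chi^5$, we get $\E|S_2-\chi|\lesssim\chi w^{-9/8}$ and $\E|S_3-\E S_3|\lesssim\chi^3w^{-3/8}$. Since $uw^{-9/8}\le N^{-1/3}K^{-1/8}$, Markov's inequality gives~\eqref{eq:base}. Finally $L_1^4\le NS_4$.
\end{proof}

Now add long bridges to the base, and put $q=s/(N-1)$. Two base loops of lengths $x,x'$ are joined by a Poisson$(qxx')$ number of long bridges. From now on a \emph{cluster} is a connected component of base loops under long bridges. Each loop lies in a cluster, and a cluster whose long bridges form a tree is a single loop.

Given the base, the cluster of a uniform point is dominated by a branching process. Its individuals have independent lengths, each distributed as the length of the base loop of a uniform point. An individual of length $x$ has a Poisson$(qNx)$ number of children.

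\begin{proposition}\label{prop:transfer}
Let $\beta_b\le\beta-\Delta\le\beta\le\beta_c+\be$ and $1/(\be N)\le h\le K\be^2/10$. For $\Phi$ as in Proposition~\ref{prop:comp},
\[
|\E_{\beta,0}\Phi-\E_{\beta-\Delta,\Delta}\Phi|\le K^{-10}\be^2N\Delta .
\]
\end{proposition}
\begin{proof}
Put $\mu=K^{1/2}\be$ and $h_0=\mu^2/10$. We first show that $M_{h_0}\le4\mu$ with overwhelming probability, throughout the triangle $\beta'\ge\beta_b$, $s\ge0$, $\beta'+s\le\beta_c+\be$.

Start on the side $\beta'=\beta_b$, where $qN\le u+3\be$. Let $x=h_0+(u+3\be)\mu$. By~\eqref{eq:ode}, the base satisfies
\[
\E M_x\le x\chi-\tfrac12x^2\E S_3+\tfrac16x^3\E S_4=\mu-(2/5+o(1))\mu^2/u .
\]
Lemma~\ref{lem:conc} bounds the fluctuations of $M_x$ by $O^*\big((\mu^2/u)(\mu^3N)^{-1/2}\big)=o(\mu^2/u)$. So with overwhelming probability the base has $M_x\le\mu$. The probability that the branching process contains a pin of intensity $h_0$ is the least solution of $y=M_{h_0+qNy}$, with $M$ evaluated on the base. It is therefore at most $\mu$. Hence $\E_{\beta_b,s}M_{h_0}\le(1+o(1))\mu$.

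Next move along a segment on which $\beta'+s$ is constant. As long as $\E M_{h_0}\le2\mu$, Lemma~\ref{lem:conc} gives $M_{h_0}\le4\mu$ with overwhelming probability. For $1/(\be N)\le h\le h_0$ we have $M_h\le M_{h_0}$, so Proposition~\ref{prop:comp} yields
\begin{equation}\label{eq:rate}
|\partial_\beta\E\Phi-\partial_s\E\Phi|\lesssim N\mu^2(1/D+\mu).
\end{equation}
Apply this with $h=h_0$ and $\Phi$ equal to half the number of pins not fixed by $\tau$. Then $\E\Phi=h_0N\,\E M_{h_0}/2$. So along the segment $\E M_{h_0}$ changes by $O^*(u(1/D+\mu))=o(\mu)$, and it never reaches $2\mu$.

Thus~\eqref{eq:rate} holds in the whole triangle. Its right side is at most $K^{-28}\be^2N$, and we integrate from $(\beta-\Delta,\Delta)$ to $(\beta,0)$.
\end{proof}

\begin{corollary}\label{cor:transfer}
Let $\beta_b\le\beta-\Delta\le\beta\le\beta_c+\be$ and $\be^2N\Delta\le K^2$. If $(L_i/(\be N))_{i\ge1}$ converges in distribution under one of $\P_{\beta,0}$ and $\P_{\beta-\Delta,\Delta}$, then it has the same limit under the other.
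\end{corollary}
\begin{proof}
Take $h=\Lambda^2/(\be N)$. Applying Proposition~\ref{prop:transfer} to indicator functions shows that the two laws of the cycle type of $\tau$ are within $K^{-8}$ in total variation. The number of pins on $\cC$ is Poisson with mean $\Lambda^2|\cC|/(\be N)$. By Chernoff's bound, with high probability each of these numbers is within $\Lambda^{-1/4}(\Lambda^2+\text{its mean})$ of its mean.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We prove (i)--(iii) for $t_c=\beta_cN/2$, so that $\beta=\beta_c+\eps$ with $\eps=\lambda N^{-1/3}$. The statements are not affected by changing $\beta_c$ by $o(N^{-1/3})$, and then Proposition~\ref{prop:ode} gives the bound on $|t_c-N/2|$. Whenever we condition on the base we assume~\eqref{eq:base}, and we write $x_i$ for its loop lengths and $S_j$ for its moments. With $s=\beta-\beta_b$, we then have
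\begin{equation}\label{eq:q}
qN=1/S_2+\eps+o(\be).
\end{equation}

\subsection{Subcritical phase}

If $\beta\le\beta_*$, then $\chi(\beta)\le N^{1/3}/K$, and $\P(L_1\ge\delta N^{2/3})\le\chi/(\delta^2N^{1/3})\to0$ for every $\delta>0$.

If $\beta>\beta_*$, take $\beta_b=\beta_*$ and work under $\P_{\beta_b,\beta-\beta_b}$. Given the base, the branching process and~\eqref{eq:q} bound the mean length of the cluster of a uniform point by
\[
\frac{S_2}{1-qNS_2}=\frac{1+o(1)}{|\eps|}=o(N^{1/3}).
\]
So $L_1/N^{2/3}\to0$ in probability here too, and Corollary~\ref{cor:transfer} gives (i).

\subsection{Critical window}

By Corollary~\ref{cor:transfer} we may work under $\P_{\beta_b,\beta-\beta_b}$ and condition on the base. We follow the loops one after another, revealing long bridges when the walk meets them.

Consider the loops formed by the base and the bridges revealed so far. The part of the current loop not yet travelled is the \emph{active arc}. Every other loop is either finished, or an untouched base loop, or a \emph{waiting} loop which was split off earlier and has not been travelled. The walk meets new bridges at rate $q$ for each untravelled point at its current height.
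\begin{itemize}
\item A bridge to an untouched or a waiting loop splices that loop into the active arc.
\item A bridge to the point at distance $k$ ahead on the active arc turns the skipped part into a waiting loop of length $k$.
\item When the active arc is used up, a loop of $\omega$ is finished. Its length is the time spent on it. We continue with the most recent waiting loop.
\end{itemize}
Realise the discovery of base loops by independent exponential times $T_i$ of rates $qx_i$. If there is nothing left to travel, wait for the next $T_i$ and start on that loop. This is the usual encoding of multiplicative random graphs~\cite{Aldous,AL}. The total active and waiting length at time $t$ is
\[
X(t)=\sum_ix_i\1\{T_i\le t\}-t
\]
reflected at its running minimum, and the excursions correspond to the clusters.

For $t=O(N^{2/3})$ we have $qt\max_ix_i\to0$, by Lemma~\ref{lem:base}. Chebyshev's inequality and monotonicity give $\sum_ix_i^2\1\{T_i\le t\}=q(t+o(N^{2/3}))NS_3$, uniformly in such $t$. By~\eqref{eq:base} and~\eqref{eq:q}, the compensator of $X$ at time $rN^{2/3}$ is therefore
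\[
S_2N^{1/3}\big(\lambda_0r-r^2/2+o(1)\big).
\]
The martingale part has predictable quadratic variation $(r+o(1))S_2^2N^{2/3}$ and jumps of size $o(S_2N^{1/3})$. By the martingale central limit theorem, $X(rN^{2/3})/(S_2N^{1/3})$ converges to $\mathbf B(r)+\lambda_0r-r^2/2$, uniformly on compact sets.

Stack the waiting loops in their order of creation, with the active arc on top. Up to rounding by one unit, bridges into this stack are then the points of an independent Poisson process of intensity $q$ which lie under the reflected graph of $X$. After rescaling, the intensity is $qS_2N\to1$ and the rounding vanishes. The three rules above become the rules which define $\xi^{\lambda_0}$.

On a bounded time interval the limit has finitely many Poisson points. Almost surely none of them is at the height of an endpoint of a stack interval or on the graph of $R$. By the strong Markov property, $\mathbf B(r)+\lambda_0r-r^2/2$ immediately goes lower after each cut and after the end of each excursion. So the lengths of the pieces depend continuously on the path and the points, almost surely, and the loop lengths found in bounded rescaled time converge.

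It remains to exclude long loops found later. Aldous~\cite[Proposition~4]{Aldous} considers masses $m_i$ joined independently with probabilities $1-e^{-\tilde qm_im_j}$. He proves that if
\[
\frac{\sum m_i^3}{(\sum m_i^2)^3}\to1,\qquad \tilde q-\frac1{\sum m_i^2}\to\lambda_0,\qquad \frac{\max m_i}{\sum m_i^2}\to0,
\]
then the ordered cluster masses converge in $\ell^2$ to the ordered excursion lengths of $R$. These conditions hold for $m_i=x_i/N^{2/3}$ and $\tilde q=qN^{4/3}$. So for each $\delta>0$, the clusters longer than $\delta N^{2/3}$ are accounted for by the excursions of $R$. They are therefore all found by time $rN^{2/3}$, with probability tending to one as $N\to\infty$ and then $r\to\infty$. Since loops lie in clusters, this proves (ii).

\subsection{Supercritical phase}

Now $\be=\eps$ and $\eps^3N\to\infty$. Let $\hat M_h$ be the number of pins not fixed by $\tau$, divided by $hN$. Let $\rho_h$ be the total length of the loops with a pin, divided by $N$. Given $\omega$, both have mean $M_h$ and variance at most $CM_h/(hN)$, since the loops receive independent Poisson numbers of pins.

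Let $\varphi:[0,\infty)\to[0,1]$ be smooth and eventually constant. Below, constants may depend on $\varphi$. Replacing $\varphi(M_h/\eps)$ by $\varphi(\hat M_h/\eps)$ changes its mean by $O((\eps hN)^{-1/2})$. For this use the Lipschitz bound when $M_h=O(\eps)$, and Chebyshev's inequality otherwise. A transposition changes $\varphi(\hat M_h/\eps)$ by $O(1/(\eps hN))$. So in the range of Proposition~\ref{prop:transfer},
\begin{equation}\label{eq:phi}
\big|\E_{\beta,0}\varphi(M_h/\eps)-\E_{\beta-\Delta,\Delta}\varphi(M_h/\eps)\big|=O\big(K^{-10}\eps\Delta/h+(\eps hN)^{-1/2}\big).
\end{equation}

\begin{lemma}\label{lem:sellke}
Fix $\theta>0$ and $\alpha\in[-1,1]$, and put $y=\alpha+\sqrt{\alpha^2+2\theta}$. Let $h=(\theta+o(1))\eps^2$ and $\beta'=\beta_c+(\alpha+o(1))\eps\le\beta_c+\eps$. Under $\P_{\beta',0}$, with high probability $M_h\le(y+o(1))\eps$. If $\alpha=-1$, then $M_h/\eps\to y$ in probability.
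\end{lemma}
\begin{proof}
By~\eqref{eq:phi} we may work under $\P_{\beta_b,\beta'-\beta_b}$ and condition on the base, so that $qN=1/S_2+(\alpha+o(1))\eps$. As $\eps hN\to\infty$, we may also replace $M_h$ by $\rho_h$.

Explore the clusters containing a pin, starting from all base loops with a pin. As in Sellke's construction~\cite{Sellke}, their total length is the first $t$ with $Z(t)\le t$, where
\[
Z(t)=\sum_ix_i\1\{\text{loop $i$ has a pin, or }T_i\le t\}.
\]
The mean of $Z(t)$ is $NM_{h+qt}$, evaluated on the base. Expanding to third order and using~\eqref{eq:base}, we get uniformly for bounded $z$
\[
\E Z(z\eps N)-z\eps N=\eps^2NS_2\big(\theta+\alpha z-z^2/2+o(1)\big).
\]
By symmetrisation and Doob's inequality, the maximum of $|Z-\E Z|^2$ over this range has mean $O((h+q\eps N)NS_3)=O(\eps NS_2^2)$. This is $o((\eps^2NS_2)^2)$. So the clusters with a pin have total length $(y+o(1))\eps N$ with high probability, which gives the upper bound.

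Let $\alpha=-1$. The clusters which are trees are single loops, so it suffices to bound the total length of the others. Sum over a path of $i\ge0$ long bridges from the base loop of a uniform point to a cycle of $k+1\ge1$ long bridges. The probability that the point is in a cluster with a cycle is at most
\[
qS_3\sum_{i,k\ge0}(qNS_2)^{i+k}=\frac{1+o(1)}{\eps^2N}=o(\eps).\qedhere
\]
\end{proof}

Next we show that the full length $2\eps N$ is carried by cycles of order $\eps N$. Let $\Omega$ be the set of nonincreasing nonnegative sequences with sum one.

\begin{lemma}\label{lem:mass}
Let $\beta'=\beta_c+(1+o(1))\eps\le\beta_c+\eps$ and $\pi_i=L_i/(2\eps N)$. Under $\P_{\beta',0}$ the sequence $\pi$ is tight and all its limit laws are supported on $\Omega$. Moreover $\sum_{i>k}\pi_i^2\to0$ in probability as $N\to\infty$ and then $k\to\infty$.
\end{lemma}
\begin{proof}
For $\Theta>0$ put
\[
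f_\Theta=\frac{M_{\Theta/(\eps N)}}{2\eps}=\sum_i\pi_i(1-e^{-2\Theta\pi_i}).
\]
Since $M_h$ increases with $h$, Lemma~\ref{lem:sellke} with $\alpha=1$ and $\theta\downarrow0$ shows that $f_\Theta\le1+o(1)$ with high probability, for each fixed $\Theta$. This gives tightness. It also gives $\sum_{\pi_i\le\delta}\pi_i^2\le C\delta f_{1/\delta}\le2C\delta$ with high probability. The last claim follows, and $f_\Theta$ passes to the limit. So every limit has sum at most one. It remains to prove that for each $c\in(0,2)$ and $\Theta\ge2$,
\begin{equation}\label{eq:lower}
\P(f_\Theta\ge c/2)\ge1-O(\Theta^{-1/2})-o(1),
\end{equation}
with a constant depending on $c$.

Since $c<2$, we can choose $c<c'<\sqrt{1+4c}-1$. Let $\varphi$ be nondecreasing, equal to $0$ on $[0,c]$ and to $1$ on $[c',\infty)$. We let $h$ decrease at speed $c\eps$ while $\beta$ increases, so that $h=\Theta/(\eps N)$ when $\beta=\beta'$. We start at $\beta'-2\eps$, where $h=(2c+o(1))\eps^2$. There $\E\varphi(M_h/\eps)\to1$, by Lemma~\ref{lem:sellke} with $\alpha=-1$ and $\theta=2c$.

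First consider adding long bridges instead of short ones. Sum~\eqref{eq:jump} against the rates of merging and splitting. The merges give $M_h\partial_hM_h$, up to the excluded pairs of equal loops. Those pairs and the splits each cost at most $CM_h/(h^2N)$. Thus
\[
\text{the drift of $M_h$ in $s$ is at least }M_h\partial_hM_h-CM_h/(h^2N).
\]
By~\eqref{eq:jump} the jumps of $M_h$ are at most $\eps$, and their squares accumulate at rate at most $CM_h^2/(h^2N)$. Now let $h$ decrease at speed $c\eps$ as $s$ increases. The drift of $\varphi(M_h/\eps)$ vanishes if $M_h>3\eps$, and by Taylor's formula it is always at least
\[
\eps^{-1}\varphi'(M_h/\eps)\,(M_h-c\eps)\,\partial_hM_h-O\big(1/(h^2N)\big).
\]
The first term is nonnegative. So if $h'=h-c\eps\Delta\ge h/2$, then for any starting value $\beta''$,
\[
\E_{\beta'',\Delta}\varphi(M_{h'}/\eps)\ge\E_{\beta'',0}\varphi(M_h/\eps)-O\big(1/(\eps hN)\big).
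\]
By~\eqref{eq:phi}, we can replace $\E_{\beta'',\Delta}$ by $\E_{\beta''+\Delta,0}$ at a cost $O(K^{-10}+(\eps hN)^{-1/2})$. We reach $\beta'$ in $O(\log N)$ such steps, each but the first halving $h$. The total loss is $O(K^{-10}\log N+\Theta^{-1/2})$, which proves~\eqref{eq:lower}.
\end{proof}

We can now finish the proof of (iii). Let $\Pi$ be the split--merge kernel on $\Omega$. It samples two parts independently, with probabilities equal to their sizes. It merges them if they are different, and otherwise splits the part uniformly. Diaconis, Mayer-Wolf, Zeitouni and Zerner~\cite{DMZZ} proved that $\mathrm{PD}(1)$ is its only invariant probability measure.

For an integer $\kappa\ge0$ put $\Delta_\kappa=\kappa/(2\eps^2N)=o(\eps)$. By Lemma~\ref{lem:mass}, every subsequence has a further subsequence along which, for each $\kappa$, the law of $\pi$ under $\P_{\beta-\Delta_\kappa,0}$ converges to a measure $\nu_\kappa$ on $\Omega$. We claim that
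\begin{equation}\label{eq:semigroup}
\nu_0=\nu_\kappa e^{\kappa(\Pi-I)} .
\end{equation}
By Corollary~\ref{cor:transfer}, $\nu_0$ is also the limit under $\P_{\beta-\Delta_\kappa,\Delta_\kappa}$. Condition on the short bridges, and let $\mathcal U$ be the union of their $k$ longest loops. The number of long bridges inside $\mathcal U$ is Poisson with mean $\kappa(\sum_{i\le k}\pi_i)^2+o(1)$. In the limit they act on $\mathcal U$ as steps of the split--merge chain.

The other loops are dominated by a branching process with mean offspring $r=(2+o(1))\kappa\sum_{i>k}\pi_i^2$. By Lemma~\ref{lem:mass}, $r\to0$ in probability as $N\to\infty$ and then $k\to\infty$. When $r\le1/2$, the expected length attached to $\mathcal U$ is $O(r\eps N)$, and the expected number of paths which leave $\mathcal U$ and return to it is $O(r)$. The squared lengths of the remaining clusters have expected sum $O(\eps^2N^2\sum_{i>k}\pi_i^2)$. So the other loops have no effect in the limit, and~\eqref{eq:semigroup} follows.

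By~\eqref{eq:semigroup}, the total variation distance between $\nu_0\Pi$ and $\nu_0$ is at most the distance between a Poisson$(\kappa)$ variable and the same variable plus one. Letting $\kappa\to\infty$ gives $\nu_0\Pi=\nu_0$. Hence $\nu_0=\mathrm{PD}(1)$, and the proof of Theorem~\ref{thm:main} is complete.\qed

\section{Open questions and discussion}\label{sec:open}

Part (iii) stops at $\eps=\Lambda^{-B}$. For larger $\eps$, a ball of radius $\ell$ around a point of a long cycle may have many exits which lead to long cycles, and~\eqref{eq:slide} fails. We expect the same conclusion for all $\eps\to0$, but we have not proved it.

The hypercube is not covered either. Its degree is of order $\log N$, so the balls that matter are not clean. One would have to treat short cycles of bridges exactly rather than as errors.

\begin{conjecture}
Statements (i)--(iii) hold, for a suitable $t_c$, on every sequence of Hamming graphs with $N\to\infty$, and (iii) holds whenever $1\ll\lambda\ll N^{1/3}$.
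\end{conjecture}

It would also be interesting to expand $t_c$ in powers of $1/n$, as was done for percolation in~\cite{FHHH}. On infinite graphs of bounded degree, infinite cycles appear strictly later than infinite clusters~\cite{Muhl}. We expect that on $H(d,n)$ with $d\ge4$ the critical windows for cycles and for clusters are disjoint.

Finally, the conjecture recalled in~\cite{MS} that there is a unique critical time on $\mathbb Z^d$ remains out of reach of our method. Proposition~\ref{prop:comp} shows that near the critical point an additional swap helps long cycles just as a uniform swap does. The proof needs a random walk to mix before its ball meets a cycle, and on $\mathbb Z^d$ it would have to be repeated scale by scale.

\end{document}
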